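\documentclass[12pt,a4paper]{report}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\keep}{\mathrm{keep}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}[2]{\llbracket #1,#2\rrbracket}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Zero-Temperature Chaos without Phase Transitions\\[2mm] in Bidimensional Models}
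\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent\textbf{Abstract:} The published examples of finite-range potentials with chaotic behavior at zero temperature give no control on the number of Gibbs measures. We construct nearest-neighbor potentials on $\ZZ^2$ that have exactly one Gibbs measure at every temperature, exponentially mixing and analytic in the inverse temperature $\beta$, and for which this measure does not converge as $\beta\to+\infty$. This answers a problem of Chazottes and Hochman. We also show that the cooling curve can be prescribed. A single line $\varphi_0+\theta\varphi_1$ of such potentials follows, for a dense set of $\theta$, any given slowly varying family of stationary one-dimensional processes. In particular it realizes every non-empty compact connected set of such processes as its exact set of zero-temperature limits, with no computability assumption. The proofs rest on a uniqueness criterion for the Gibbs measures of planar space-time models, and on a simulation theorem in which a Turing machine measures the temperature of the system that runs it.

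\medskip

\noindent\textbf{Keywords:} thermodynamic formalism, Gibbs measure, zero-temperature limit, Turing machine.

\tableofcontents

\chapter{Introduction}

A basic task of equilibrium statistical mechanics is to follow the Gibbs measures of a fixed interaction while the system is cooled. We consider classical lattice systems on
\[
\Sigma^d(\cA):=\cA^{\ZZ^d},
\]
where $\cA$ is a finite alphabet and the shift acts by $\sigma^u(x)_v=x_{u+v}$. The interaction is given by a {\it per site potential} $\varphi:\Sigma^d(\cA)\to\RR$ that depends on finitely many coordinates. We call $\varphi$ a {\it nearest-neighbor} potential if it is a sum of functions of one site or of two adjacent sites.

Let $\beta>0$, let $\Lambda\subset\ZZ^d$ be finite and let $\tau\in\Sigma^d(\cA)$. We denote by $\mu_\Lambda^\tau$ the probability measure on the configurations equal to $\tau$ outside $\Lambda$ with weights proportional to
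\[
\exp\Big(-\beta\sum_v\varphi(\sigma^vx)\Big),
\]
where the sum is over the terms that involve a site of $\Lambda$. A {\it Gibbs measure} is a probability measure whose conditional distributions in finite sets are the $\mu_\Lambda^\tau$. There is always at least one. The shift invariant ones are the {\it equilibrium measures}, which attain the pressure
\[
P(\beta\varphi)=\sup_{\mu\ \text{invariant}}\Big\{h(\mu)-\beta\int\varphi\,d\mu\Big\};
\]
see \cite{Georgii,Ruelle}. The question is what these measures do when $\beta\to+\infty$.

For $d=1$ they converge \cite{Bremont,Leplaideur,CGU}. Van Enter and Ruszel \cite{vER} found the first example of non-convergence, with continuous spins. Chazottes and Hochman \cite{CH} found examples over a finite alphabet: one of infinite range for $d=1$, and one of finite range for $d\geq3$. The case $d=2$ was settled in the thesis of Dalle Vedove \cite{DV}, see also Barbieri, Bissacot, Dalle Vedove and Thieullen \cite{BBDT}, and independently by Chazottes and Shinoda \cite{CS}. Gayral, Sablik and Taati \cite{GST} then described, up to a computable affine homeomorphism, the limit sets of the uniformly chaotic models with computable interactions. Gayral and Sablik \cite{GS} showed that such limit sets need not be robust under perturbations of the potential.

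These finite-range results rely on the variational principle and on aperiodic subshifts of finite type. They concern only the invariant Gibbs measures, and they do not tell how many there are. Chazottes and Hochman point out that the transparent form of the result would be a finite-range potential with one Gibbs measure $\mu_\beta$ for each $\beta$ and no limit. They believe that uniqueness fails in their example, and they pose the following problem in \cite[Section 1.3]{CH}: for $d\geq2$, is there a finite-range potential for which {\it every} family of Gibbs measures, invariant or not, fails to converge? Both points are left open in \cite{CS}.

We settle both, with a strong notion of uniqueness. Write $\|\cdot\|_\Delta$ for the total variation distance between marginals on $\Delta$, and $\dist$ for the distance in the maximum norm.

\begin{definition}\label{def:free}
A potential $\varphi$ is {\it free of phase transitions} if the following hold.
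\begin{description}
\item[(U)] For every $\beta>0$ there is exactly one Gibbs measure $\mu_\beta$.
\item[(M)] For every $\beta>0$ there are $C,c>0$ such that, for all finite sets $\Delta\subseteq\Lambda$ and all $\tau$,
\[
\|\mu_\Lambda^\tau-\mu_\beta\|_\Delta\leq C\sum_{u\in\Delta}e^{-c\,\dist(u,\Lambda^c)}.
\]
\item[(A)] The pressure $P(\beta\varphi)$, and $\mu_\beta(f)$ for every local function $f$, are real-analytic in $\beta>0$.
\end{description}
\end{definition}

Our first result is the following.

\begin{theorem}\label{thm:chaos}
There are an alphabet $\cA\supset\{1,2\}$ and an integer-valued nearest-neighbor potential on $\Sigma^2(\cA)$, free of phase transitions, such that for $\beta_k:=\ln(k+\frac12)$
\[
\mu_{\beta_{2k+1}}\to\delta_{\overline1}\qquad\text{and}\qquad\mu_{\beta_{2k}}\to\delta_{\overline2},
\]
where $\overline1$ and $\overline2$ are the constant configurations. The same limits, with a unique Gibbs measure at every temperature, are obtained in every dimension $d\geq2$.
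\end{theorem}

Here $\beta_{k+1}-\beta_k\to0$. Thus smaller and smaller changes of $\beta$ reverse almost every spin, although no phase boundary is ever crossed.

The main result says that the whole cooling curve can be chosen. Let $\cB$ be a finite alphabet. We identify a stationary process on $\cB^{\ZZ}$ with its extension by duplication to $\ZZ^2$, in which every column is constant, and we denote by $\cS(\cB)$ the simplex of all these measures. When $\cB\subseteq\cA$ it is a set of measures on $\Sigma^2(\cA)$. We metrize the weak* topology by
\[
\|\mu-\nu\|_*:=\sum_{i\geq1}2^{-i}|\mu(f_i)-\nu(f_i)|,
\]
where $(f_i)$ lists the indicator functions of cylinders. A family $(\nu_\beta)_{\beta\geq0}$ is {\it slowly varying} if $\sup_{0\leq s\leq1}\|\nu_{\beta+s}-\nu_\beta\|_*\to0$ as $\beta\to+\infty$. By compactness this does not depend on the metric.

\begin{theorem}\label{thm:universal}
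For every finite alphabet $\cB$ there are an alphabet $\cA\supset\cB$ and integer-valued nearest-neighbor potentials $\varphi_0,\varphi_1$ on $\Sigma^2(\cA)$ such that $\varphi_0+\theta\varphi_1$ is free of phase transitions for every $\theta\in[1,2]$. Its Gibbs measures $\mu_\beta^\theta$, and their set $\cK(\theta)$ of accumulation points as $\beta\to+\infty$, have the following properties.
\begin{enumerate}
\item For every slowly varying family $(\nu_\beta)$ in $\cS(\cB)$, there is a dense set of $\theta$ for which $\|\mu_\beta^\theta-\nu_\beta\|_*\to0$.
\item The sets $\cK(\theta)$ are exactly the non-empty compact connected subsets of $\cS(\cB)$. Each of them occurs for a dense set of $\theta$.
\item If $\beta_{k+1}-\beta_k\to+\infty$ and $(\nu_k)$ is any sequence in $\cS(\cB)$, there is a dense set of $\theta$ for which $\|\mu^\theta_{\beta_k}-\nu_k\|_*\to0$.
\item $\cK(\theta)=\cS(\cB)$ for Lebesgue almost every $\theta$, and for a residual set of $\theta$.
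\end{enumerate}
\end{theorem}

For any potential the set of zero-temperature limits is compact and connected \cite{GST}. So item 2 is a complete answer for subsets of $\cS(\cB)$, and it involves no factor map, no homeomorphism and no computability hypothesis. For instance, every stationary process is the zero-temperature limit of a nearest-neighbor model without phase transitions. Some restriction on the measures is unavoidable, see Remark~\ref{rem:area}. Item 3 gives, within one line of nearest-neighbor potentials, the sensitive dependence discovered by Coronel and Rivera-Letelier \cite{CR}, which was expected in \cite{CS} to occur at finite range.

We use neither aperiodic tilings nor the simulation theorem of Aubrun and Sablik \cite{AS}. Our potentials penalize the errors of a cellular automaton. Rare thermal defects emit long straight walls, which cut the plane into large independent rooms. In each room a Turing machine samples the thermal noise, measures $\beta$ and $\theta$, and fills the room with a periodic word of its choice.

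Several ingredients come from earlier work. The correspondence between noisy cellular automata and Gibbs measures on space-time is classical \cite{GKLM}, and Mi\k{e}kisz and Taati \cite{MT} recently used it to construct quasicrystalline states. The block argument for coupling from the past is standard, see \cite{vdBS,MaST}. Machines that print periodic words between random walls, and that recover a real parameter by sampling, appear in the work of Hellouin de Menibus and Sablik \cite{HS} on limit measures of cellular automata. The closest precedent for item 2 is due to Marsan and Sablik \cite{MS}, who realize connected compact sets as zero-noise limits of a cellular automaton by changing the bias of the noise. Their theorem is about the stationary measures of an automaton. We must control all the Gibbs measures of one interaction at all temperatures, and a boundary condition constrains the future of the automaton as well as its past. We overcome this by using that the boundary of a planar box is one-dimensional, a principle that also underlies \cite{MOS}.

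In the second chapter we introduce causal potentials and prove a criterion for the absence of phase transitions. In the third chapter we state our simulation theorem, construct the potential and check the criterion. In the last chapter we compute the Gibbs measure at low temperature and prove Theorems~\ref{thm:chaos} and~\ref{thm:universal}. Two elementary lemmas on Turing machines are proved in the appendix.

\chapter{Causal potentials}

\section{Flags, colors and noise}

We begin with the class of potentials that we use. Let $e_1,e_2$ be the canonical basis of $\ZZ^2$.

\begin{definition}\label{def:causal}
Let $\Xi$ (the {\it flags}) and $\cC$ (the {\it colors}) be finite abelian groups, and let $\cA:=\Xi\times\cC\times\cC$. Let $F=(F_1,F_2):\cA\to\cC\times\cC$, $U:\Xi\to\RR$ and $J>0$. For $x\in\Sigma^2(\cA)$ write $x_v=(\xi_v,a_v,b_v)$. The {\it noise} of $x$ at $v$ is
\[
\eta_v(x):=\big(\xi_v,\ a_v-F_1(x_{v-e_1}),\ b_v-F_2(x_{v-e_2})\big)\in\cA,
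\]
and its last two components are the {\it errors} at $v$. The associated {\it causal potential} is
\[
\varphi(x):=E(\eta_0(x)),\qquad E(\xi,g_1,g_2):=U(\xi)+J\,\one_{g_1\neq0}+J\,\one_{g_2\neq0}.
\]
A flag $\xi$ is {\it blocking} if $F(\xi,\cdot,\cdot)$ is constant.
\end{definition}

The site $v$ receives the color $a_v$ from the west and $b_v$ from the south. It emits $F_1(x_v)$ to the east and $F_2(x_v)$ to the north, and every mismatch costs $J$. So $\varphi$ is a nearest-neighbor potential. The group structures serve only for bookkeeping.

We call $t(v):=v_1+v_2$ the {\it time} of $v$. Once $x_{v-e_1}$ and $x_{v-e_2}$ are fixed, the map $x_v\mapsto\eta_v(x)$ is a bijection of $\cA$. Hence arbitrary spins up to a given time have a unique continuation with prescribed noise at later times. Also, two configurations with the same noise at $v$ can differ at $v$ only if they differ at $v-e_1$ or at $v-e_2$.

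Let $p_\beta$ be the probability on $\cA$ proportional to $e^{-\beta E}$, and let $\PP_\beta:=p_\beta^{\otimes\ZZ^2}$.

\begin{definition}
Let $\eta\in\cA^{\ZZ^2}$ and $n\geq1$. A site $v$ is {\it $n$-determined} if all the configurations whose noise coincides with $\eta$ at the times in $(t(v)-n,t(v)]$ have the same spin at $v$. We set
\[
\rho_n(\beta):=\PP_\beta(0\text{ is not $n$-determined}).
\]
\end{definition}

This property of $v$, and the common spin, depend only on the $\eta_u$ with $u\leq v$ coordinatewise and $t(u)>t(v)-n$. The aim of this chapter is the following criterion.

\begin{theorem}\label{thm:criterion}
Let $\varphi$ be a causal potential with a blocking flag. Assume that for every $\beta>0$ there is $n\geq2$ with $n\rho_n(\beta)<1/64$. Then $\varphi$ is free of phase transitions.
\end{theorem}

In the rest of the chapter we fix $\beta$ and such an $n$. The positive constants $C,c$ may depend on $\varphi,\beta,n$ and may change from line to line.

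\section{Coupling from the past}

For $j,k\in\ZZ$ define the {\it block} $I_{j,k}$ of {\it level} $k$ and its region $R_{j,k}$ by
\begin{align*}
I_{j,k}&:=\{v:\ t(v)=kn,\ jn\leq v_1<(j+1)n\},\\
R_{j,k}&:=\{v:\ (k-1)n<t(v)\leq kn,\ (j-1)n\leq v_1<(j+1)n\}.
\end{align*}
The {\it parents} of $I_{j,k}$ are $I_{j-1,k-1}$ and $I_{j,k-1}$. The spins in a block are determined by the spins in its parents and the noise in its region.

A block is {\it open} if one of its sites is not $n$-determined. This depends only on the noise in its region and has probability less than $1/64$. The {\it backward cluster} of a block $I$ consists of the blocks that can be reached from $I$ by moving repeatedly to an open parent. The {\it forward cluster} is defined in the same way with children. The block $I$ itself is not counted.

\begin{lemma}\label{lem:cluster}
Under $\PP_\beta$, each of the two clusters of a given block has at least $m$ elements with probability at most $2^{-m}$. Consequently $\rho_r(\beta)\leq Ce^{-cr}$ for all $r\geq 1$.
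\end{lemma}

\begin{proof}
Among $m$ distinct blocks $I_{j,k}$, at least $m/2$ have the same parity of $j$, and these have disjoint regions. So $m$ given blocks are all open with probability at most $8^{-m}$. If a cluster of $I$ has at least $m$ elements, then $I$ is the root of a binary tree whose $m$ other vertices are distinct open blocks. The number of binary trees with $m+1$ vertices is a Catalan number, at most $4^m$. This proves the first claim.

Suppose that $0$ is not $Kn$-determined. Take two configurations that witness this and trace their difference backward from $0$. We find open blocks at the levels $0,-1,\dots,-(K-1)$, each a parent of the previous one. Hence $\rho_{Kn}\leq2^{-(K-1)}$. Since $\rho_r$ is non-increasing in $r$, the second claim follows.
\end{proof}

For $\PP_\beta$-almost every $\eta$, every site is therefore $r$-determined for some $r$, and at most one configuration has noise $\eta$. By compactness there is one, which we call $\Psi(\eta)$. The map $\Psi$ is measurable and commutes with the shift. We define
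\[
\mu_\beta:=\Psi_*\PP_\beta .
\]

\section{Uniqueness of the Gibbs measure}

We must show that, under any boundary condition, the noise far from the boundary is almost distributed as $\PP_\beta$. We start with a crude bound. Let $\Lambda_L:=\ii{-L}{L}^2$ and $C_1:=6\beta\osc(E)$, where $\osc(E)=\max E-\min E$.

\begin{lemma}\label{lem:box}
Let $L\geq1$ and $\Lambda\supseteq\Lambda_L$. For every $\tau$, the law of $\eta(x)|_{\Lambda_L}$ under $\mu_\Lambda^\tau$ is at most $e^{C_1L}$ times its law under $\PP_\beta$. Moreover
\[
P(\beta\varphi)=\ln\sum_{g\in\cA}e^{-\beta E(g)}.
\]
\end{lemma}

\begin{proof}
By conditioning on the spins outside $\Lambda_L$ we may assume $\Lambda=\Lambda_L$. Fill the box in order of increasing time. This shows that $x\mapsto\eta(x)|_{\Lambda_L}$ is a bijection from the configurations with boundary condition $\tau$ onto $\cA^{\Lambda_L}$. The energy is $\sum_{v\in\Lambda_L}E(\eta_v)$ plus the terms of the $2(2L+1)\leq6L$ sites just above or just to the right of the box. These extra terms vary by at most $6L\osc(E)$, which gives the bound. It also shows that the partition function is $(\sum_ge^{-\beta E(g)})^{|\Lambda_L|}e^{O(L)}$, which gives the pressure.
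\end{proof}

For $u\in\ZZ^2$ and $g\in\cA$, let $T_{u,g}x$ be the configuration that equals $x$ before time $t(u)$, and whose noise is that of $x$ except that $g$ is added at $u$. The map $T_{u,g}$ is a bijection with inverse $T_{u,-g}$.

The next lemma is the key estimate. It says that the effect of this change dies out before it reaches the boundary. The factor $e^{C_1L}$ of Lemma~\ref{lem:box} is too large to deduce this from Lemma~\ref{lem:cluster} alone. However, it is small enough to force the effect to be confined to a bounded number of sites at many times, and at each such time the blocking flags have a chance to stop it.

\begin{lemma}\label{lem:damage}
For every finite $\Lambda$, every $\tau$, every $u\in\Lambda$ and every $g\in\cA$,
\[
\mu_\Lambda^\tau\big(T_{u,g}x\neq x\text{ at some site outside }\Lambda\big)\leq Ce^{-c\,\dist(u,\Lambda^c)}.
\]
\end{lemma}

\begin{proof}
We may take $u=0$. Write $\nu:=\mu_\Lambda^\tau$, $x':=T_{0,g}x$ and $L:=\dist(0,\Lambda^c)-1$. We may assume $L\geq2n$. Put $K:=\lfloor L/n\rfloor-1$, so that $1\leq K$ and $(K+1)n\leq L\leq3Kn$. For $s\geq0$ let
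\[
D_s:=\{v:\ t(v)=s,\ x_v\neq x'_v\}.
\]
This set is measurable with respect to the $\sigma$-algebra $\mathcal F_s$ generated by the spins of $x$ up to time $s$. We have $D_0\subseteq\{0\}$ and $D_{s+1}\subseteq D_s+\{e_1,e_2\}$. If $D_{Kn}=\emptyset$, then $x'=x$ outside $\Lambda_L\subseteq\Lambda$. So it is enough to bound $\nu(D_{Kn}\neq\emptyset)$.

{\it Step 1.} The configurations $x$ and $x'$ have the same noise at all positive times. So a block of level $k\geq1$ that meets $D_{kn}$ is open for $\eta(x)$, and one of its parents meets $D_{(k-1)n}$. Hence it belongs to the forward cluster of $I_{0,0}$.

Fix an integer $m$ with $2^{-m}e^{3nC_1}\leq\frac12$. Let $G$ be the event that this cluster has fewer than $mK$ blocks in the levels $1,\dots,K$. It depends only on the noise in the regions $R_{j,k}$ with $0\leq j\leq k$ and $1\leq k\leq K$. These regions lie in $\ii{-2n}{(K+1)n}^2\subseteq\Lambda_L$. By Lemmas~\ref{lem:cluster} and~\ref{lem:box},
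\[
\nu(G^c)\leq e^{C_1L}2^{-mK}\leq2^{-K}.
\]
Call a level $k\in\ii1K$ {\it thin} if $0<|D_{kn}|\leq2mn$. On $G$, fewer than $K/2$ levels contain $2m$ or more blocks of the cluster. So on $G\cap\{D_{Kn}\neq\emptyset\}$ there are at least $K/2$ thin levels.

{\it Step 2.} Suppose that $k$ is thin, and let $S:=D_{kn}+\{e_1,e_2\}$. This is an $\mathcal F_{kn}$-measurable set of at most $4mn$ sites of $\Lambda$, all at time $kn+1$. A spin enters three terms of the energy. So, given all the other spins, its flag is blocking with probability at least $q:=|\cA|^{-1}e^{-3\beta\osc(E)}$. Therefore, given $\mathcal F_{kn}$, all the flags in $S$ are blocking with probability at least $\varepsilon:=q^{4mn}$.

In that case $F(x_v)=F(x'_v)$ for every $v$ at time $kn+1$. Indeed, outside $S$ the two spins agree, and in $S$ they carry the same blocking flag. It follows that $D_{kn+2}=\emptyset$. As $n\geq2$, no later level is thin.

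We apply this successively at the first, second, \dots\ thin level. The probability that there are more than $i$ thin levels is then at most $(1-\varepsilon)^i$. Together with Step 1,
\[
\nu(D_{Kn}\neq\emptyset)\leq2^{-K}+(1-\varepsilon)^{K/2-1}\leq Ce^{-cL}.\qedhere
\]
\end{proof}

We now turn this estimate into independence of the noise.

\begin{lemma}\label{lem:iid}
Let $V\subseteq\Lambda$ be finite sets, and let $\pi_V$ be the law of $\eta(x)|_V$ under $\mu_\Lambda^\tau$. Then
\[
\|\pi_V-p_\beta^{\otimes V}\|_{TV}\leq C\sum_{u\in V}e^{-c\,\dist(u,\Lambda^c)}.
\]
\end{lemma}

\begin{proof}
Write $\nu=\mu_\Lambda^\tau$ and $p=p_\beta$, and fix $u\in V$. Let $\Omega_g$ be the event that $T_{u,g}x=x$ outside $\Lambda$. On $\Omega_g$ the map $T_{u,g}$ preserves the boundary condition and changes only one term of the energy. So
\[
\nu(\{T_{u,g}x\})\,p(\eta_u(x))=\nu(\{x\})\,p(\eta_u(x)+g).
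\]
Let $\zeta\in\cA^V$, and let $\zeta^g$ be $\zeta$ with $g$ added at $u$. We sum over the $x\in\Omega_g$ with $\eta(x)|_V=\zeta$. Since $T_{u,g}$ is injective,
\[
\pi_V(\zeta^g)\,p(\zeta_u)\geq\big(\pi_V(\zeta)-\nu(\Omega_g^c,\ \eta|_V=\zeta)\big)\,p(\zeta_u+g).
\]
Summing over $g$ gives
\[
\pi_V(\zeta)-p(\zeta_u)\,\pi_{V\setminus\{u\}}(\zeta|_{V\setminus\{u\}})\leq\sum_g\nu(\Omega_g^c,\ \eta|_V=\zeta).
\]
We now sum the positive parts over $\zeta$ and use Lemma~\ref{lem:damage}:
\[
\|\pi_V-p\otimes\pi_{V\setminus\{u\}}\|_{TV}\leq\sum_g\nu(\Omega_g^c)\leq Ce^{-c\,\dist(u,\Lambda^c)}.
\]
The lemma follows by removing the sites of $V$ one at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
{\it Property (M).} For $u\in\Delta$ let $r_u:=\dist(u,\Lambda^c)$ and $s_u:=\lceil r_u/2\rceil$. Let $V$ be the union over $u\in\Delta$ of the triangles $\{v\leq u:\ t(v)>t(u)-s_u\}$. The triangle of $u$ has at most $s_u^2$ sites, all at distance more than $r_u/2$ from $\Lambda^c$.

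Couple $x\sim\mu_\Lambda^\tau$ and $\eta\sim\PP_\beta$ so that $\eta(x)|_V=\eta|_V$ with maximal probability. If this equality holds and every $u\in\Delta$ is $s_u$-determined, then $x=\Psi(\eta)$ on $\Delta$. By Lemmas~\ref{lem:cluster} and~\ref{lem:iid},
\[
\|\mu_\Lambda^\tau-\mu_\beta\|_\Delta\leq\sum_{u\in\Delta}\big(\rho_{s_u}+Cs_u^2e^{-cr_u/2}\big),
\]
and this is (M).

{\it Property (U).} Every Gibbs measure is an average of the measures $\mu_\Lambda^\tau$. Letting $\Lambda$ increase to $\ZZ^2$ in (M), we see that it equals $\mu_\beta$.

{\it Property (A).} The pressure is analytic by Lemma~\ref{lem:box}. Let $f$ be local. Since $\rho_n$ is continuous, the same $n$ works for all real $\beta'$ near $\beta$.

Choose a level below the support of $f$. Then $f\circ\Psi$ is a function of the noise in a finite set $V_0$ and of the spins in finitely many blocks of that level. We reveal the noise in $V_0$ and in the regions of these blocks. Whenever a block turns out to be open, we also reveal the regions of its parents, and so on. By Lemma~\ref{lem:cluster} this exploration stops $\PP_{\beta'}$-almost surely, and the number $N$ of revealed sites has an exponential tail under $\PP_\beta$. When it stops, the revealed noise determines the spins in all examined blocks, from the lowest level upward, and hence it determines $f\circ\Psi$. Thus
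\[
\mu_{\beta'}(f)=\sum_{(V,\zeta)}f_{V,\zeta}\prod_{v\in V}p_{\beta'}(\zeta_v),\qquad|f_{V,\zeta}|\leq\|f\|_\infty,
\]
where $(V,\zeta)$ runs over the possible outcomes of the exploration. Choose $\varepsilon>0$ with $\EE_\beta(1+\varepsilon)^N<\infty$. For complex $\beta'$ near $\beta$ we have $|p_{\beta'}|\leq(1+\varepsilon)p_\beta$. So the series converges uniformly there and its sum is holomorphic.
\end{proof}

\chapter{Main Construction}

In this chapter we associate a causal potential with a Turing machine. We first replace the machine by a queue automaton and draw its computation with tiles. Then we add the walls, and we check the criterion of Theorem~\ref{thm:criterion}.

\section{Turing machines and the simulation theorem}

\begin{definition}
A {\it thermal machine} over $\cB$ is a Turing machine, started on a blank tape, that may toss two coins. The tosses are independent. The first coin shows heads with probability $1/(1+e^{\beta})$ and the second with probability $1/(1+e^{\theta\beta})$, where $\theta\in[1,2]$. The program does not depend on $\beta$ or $\theta$.

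When the machine halts, its tape contains a non-empty word $W$ over $\cB$, the {\it output}. If it never halts we let $W$ be a fixed letter. The machine is {\it fast} if there is an integer $\alpha\geq1$ such that, for every $\theta$, it halts within $e^{\alpha\beta}$ steps with probability tending to one as $\beta\to+\infty$.
\end{definition}

For a non-empty word $w$ over $\cB$, let $\lambda_w\in\cS(\cB)$ be the invariant measure on the orbit of the configuration with constant columns whose rows are $\cdots www\cdots$.

\begin{theorem}[Simulation theorem]\label{thm:simulation}
For every fast thermal machine over $\cB$ there are an alphabet $\cA\supset\cB$ and integer-valued nearest-neighbor potentials $\varphi_0,\varphi_1$ on $\Sigma^2(\cA)$ such that, for every $\theta\in[1,2]$, the potential $\varphi_0+\theta\varphi_1$ is free of phase transitions and
\[
\lim_{\beta\to+\infty}\big\|\mu_\beta^\theta-\EE_{\beta,\theta}[\lambda_W]\big\|_*=0 .
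\]
\end{theorem}

We fix the machine and its exponent $\alpha$. A {\it queue automaton} has a finite set of states $Q$, a finite alphabet $\Gamma$, an initial state $q_0$ and an initial queue made of one symbol $\gamma_0$. At each step it removes the first symbol $\gamma$ of the queue and reads a pair of coins $c\in\{0,1\}^2$. A rule
\[
(q,\gamma,c)\mapsto(q',y,o)
\]
gives the new state $q'$, a possibly empty word $y$ over $\Gamma$ that is appended to the queue, and a printed letter $o\in\cB$. The following standard fact is proved in the appendix.

\begin{lemma}\label{lem:queue}
There are a constant $C_2$ and a queue automaton, whose queue is never empty, with the following property. Fed with independent tosses of the two coins, it simulates a run of the thermal machine with the correct law. If this run halts after $s$ steps with output $W$, then from step $C_2s^2$ on the automaton prints $W$ cyclically.
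\end{lemma}

\section{The tiles}

Let $\ell\geq1$ bound the length of the appended words. The set $\cT$ of {\it contents} consists of:
\begin{itemize}
\item two symbols $\sharp$ (empty) and $\circ$ (used);
\item the elements of $\Gamma$ and of $Q\times\Gamma$;
\item the {\it messages} $(o,y,q)$, where $o\in\cB$, $y$ is a word over $\Gamma$ of length at most $\ell$, and $q\in Q\cup\{*\}$.
\end{itemize}
A site receives a content $\mathsf w$ from the west and a content $\mathsf s$ from the south, and it carries a pair of coins $c$. It emits to the east and to the north the pair $\Phi(\mathsf w,\mathsf s,c)\in\cT\times\cT$ defined as follows.
\begin{description}
\item[(R1)] If $\mathsf w=(q,\gamma)$ and $(q,\gamma,c)\mapsto(q',y,o)$, it emits $\circ$ to the east and $(o,y,q')$ to the north. If $\mathsf w=\mathsf s=\sharp$, it does the same with $(q,\gamma)=(q_0,\gamma_0)$.
\item[(R2)] If $\mathsf w=\circ$, it emits $(\circ,\circ)$.
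\item[(R3)] Let $\mathsf w\in\Gamma\cup\{\sharp\}$ and $\mathsf s=(o,y,q)$. If $\mathsf w=\sharp$ and $y$ is not empty, first remove the first symbol of $y$ and put it in place of $\mathsf w$. Then emit $(o,y,*)$ to the north. Emit to the east $\mathsf w$ if $q=*$, and $(q,\mathsf w)$ if $q\in Q$ and $\mathsf w\in\Gamma$.
\item[(R4)] Every output not specified above is $\sharp$.
\end{description}

Each column performs one step of the automaton, and the printed letter travels up that column.

\begin{lemma}\label{lem:quadrant}
Apply $\Phi$ on the quadrant $\{(i,j):i,j\geq1\}$, with $\sharp$ entering from the left and from below. Let $o_i$ be the letter printed at step $i$ when the automaton is fed with the coins of the sites $(1,1),(2,2),\dots$ If $j\geq\ell i+2$, then the site $(i,j)$ receives $\sharp$ from the west and $(o_i,\emptyset,*)$ from the south.
\end{lemma}

\begin{proof}
Number the symbols $\gamma^1=\gamma_0,\gamma^2,\dots$ in the order in which they enter the queue. Let $n_i$ be the number that have entered before step $i$, and let $q^i$ be the state at that moment. Step $i$ removes $\gamma^i$, and $i\leq n_i\leq n_{i+1}\leq1+\ell i$. We claim that for $i\geq2$ the column $i$ receives from the west, from bottom to top,
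\[
\underbrace{\circ,\dots,\circ}_{i-1},\ (q^i,\gamma^i),\ \gamma^{i+1},\dots,\gamma^{n_i},\ \sharp,\ \sharp,\dots
\]
By the second case of (R1), the first column behaves as if this were true for $i=1$.

Assume the claim for $i$. The rows below $i$ apply (R2). The row $i$ performs step $i$ by (R1). The message then travels upward by (R3). It writes the appended word in the rows $n_i+1,\dots,n_{i+1}$ and attaches the new state to the row $i+1$. This proves the claim for $i+1$. Above the row $n_{i+1}$ the west content is $\sharp$ and the incoming message carries the empty word, and above the row $i+1$ it carries no state. The lemma follows.
\end{proof}

\section{The walls}

We identify $\cT$ with a cyclic group and take $\cC:=\ZZ/2\ZZ\times\cT$. A color consists of a {\it wall bit} and a content. A flag is a tuple
\[
\xi=(r_1,r_2,z,c_1,c_2),\qquad r_1,r_2\in\{\keep,0,1\},\quad z\in\ii0M,\quad c_1,c_2\in\{0,1\}.
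\]
The integer $M$ will be chosen in Proposition~\ref{prop:free}.

We define $F$. The wall bit $h_1$ emitted to the east is the one received from the west if $r_1=\keep$, and it is $r_1$ otherwise. The wall bit $h_2$ emitted to the north is defined in the same way from the south and $r_2$. So $h_1=1$ marks a horizontal wall and $h_2=1$ a vertical wall. A site is {\it opaque} if $h_1=1$, $h_2=1$ or $z\neq0$. An opaque site emits the contents $(\sharp,\sharp)$. Any other site emits $\Phi(\mathsf w,\mathsf s,(c_1,c_2))$, where $\mathsf w,\mathsf s$ are the contents it receives. A flag with $r_1=r_2=1$ is blocking.

Let $\kappa:=4\alpha$. The energies are $J:=7\kappa$ and
\[
U(\xi):=U_1(r_1)+U_2(r_2)+7\kappa\,\one_{z\neq0}+c_1+\theta c_2,
\]
where
\[
U_i(\keep)=0,\qquad U_i(0)=4\kappa,\qquad U_1(1)=6\kappa,\qquad U_2(1)=5\kappa.
\]
The resulting causal potential is $\varphi_0+\theta\varphi_1$, where $\varphi_1$ is the value of $c_2$ at the origin and $\varphi_0$ is integer-valued. We identify a letter $o\in\cB$ with the spin
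\begin{equation}\label{eq:letter}
\big((\keep,\keep,0,0,0),\ (0,\sharp),\ (0,(o,\emptyset,*))\big)\in\cA .
\end{equation}

Under $\PP_\beta$ the five components of the flag and the two errors are independent, and $c_1,c_2$ have the laws of the two coins. Set
\[
\delta:=e^{-\kappa\beta}.
\]
The bit $h_1$ at a site is obtained from the last value $r_1\neq\keep$ in its row by adding the wall bits of the later horizontal errors. So $h_1$ is almost surely a function of the noise. It forms a stationary two-state Markov chain along each row, and different rows are independent. The same holds for $h_2$ and the columns.

An error has probability $O(\delta^7)$. Hence, as $\beta\to+\infty$, the transition $1\to0$ has probability $\sim\delta^4$ in both chains, while $0\to1$ has probability $\sim\delta^6$ for $h_1$ and $\sim\delta^5$ for $h_2$. Therefore
\begin{equation}\label{eq:density}
\PP_\beta(h_1=1)\sim\delta^2,\qquad\PP_\beta(h_2=1)\sim\delta .
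\end{equation}
The law of the wall bits depends neither on $M$ nor on $\theta$. Walls are much longer than the distance between them, and they form rooms of width about $\delta^{-1}$ and height about $\delta^{-2}$.

\section{Absence of phase transitions}

At low temperature the walls isolate the origin. At all other temperatures the sites with $z\neq0$ do it, provided that $M$ is large.

\begin{proposition}\label{prop:free}
There is $M$ such that $\varphi_0+\theta\varphi_1$ is free of phase transitions for every $\theta\in[1,2]$.
\end{proposition}

\begin{proof}
We check the hypothesis of Theorem~\ref{thm:criterion}. For integers $R,m\geq1$ let $S:=\ii{-R}0^2$ and $n:=2R+m+1$. Consider two events.
\begin{description}
\item[$G_1$:] Each row of $S$ has a flag with $r_1\neq\keep$ among the $m$ sites just to the left of $S$, and each column of $S$ has a flag with $r_2\neq\keep$ among the $m$ sites just below $S$.
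\item[$G_2$:] Every path from $0$ with steps $-e_1,-e_2$ meets an opaque site of $S\setminus\{0\}$.
\end{description}

On $G_1\cap G_2$ the origin is $n$-determined. Indeed, take two configurations with the given noise at the times in $(-n,0]$. By $G_1$ they emit the same wall bits in $S$, namely those of the stationary chains. So they have the same opaque sites in $S$. If they differ at $0$, they emit different contents at $-e_1$ or at $-e_2$. A site of $S$ at which they emit different contents is not opaque and receives different contents. So they also emit different contents at its west or its south neighbor. Continuing in this way we obtain a path that contradicts $G_2$.

Let $s:=\min_i\PP_\beta(r_i\neq\keep)>0$. We have shown that
\begin{equation}\label{eq:rho}
\rho_n(\beta)\leq2(R+1)(1-s)^m+\PP_\beta(G_2^c).
\end{equation}

{\it Low temperature.} Take $R=\lceil\delta^{-3}\rceil$ and $m=\lceil\delta^{-5}\rceil$. We have $s\sim\delta^4$ and $R\delta^4\to0$. By \eqref{eq:density}, for large $\beta$ a given row of $S$ has $h_1=1$ at all its sites with probability at least $\delta^2/2$, and a given column has $h_2=1$ at all its sites with at least this probability. If one such row and one such column have index in $\ii{-R}{-1}$, then $G_2$ holds. By independence of the rows, and of the columns,
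\[
\PP_\beta(G_2^c)\leq2e^{-R\delta^2/2}\leq2e^{-1/(2\delta)}.
\]
So \eqref{eq:rho} gives $n\rho_n=O(\delta^{-8}e^{-1/(2\delta)})$. Hence there is $\beta_*$, independent of $M$ and $\theta$, such that $n\rho_n(\beta)<1/64$ for $\beta\geq\beta_*$.

{\it Other temperatures.} Choose $M\geq3e^{7\kappa\beta_*}$. For $\beta\leq\beta_*$ we have
\[
\PP_\beta(z=0)=(1+Me^{-7\kappa\beta})^{-1}\leq\tfrac14 .
\]
The first $R$ steps of a path from $0$ stay in $S$, so $\PP_\beta(G_2^c)\leq2^R4^{-R}$. Take $m=R$. Then the right-hand side of \eqref{eq:rho} decays exponentially in $R$, and $n\rho_n(\beta)<1/64$ for large $R$.
\end{proof}

\chapter{Analysis of the zero-temperature limit}

We keep the potential of the previous chapter and fix $\theta$. By Proposition~\ref{prop:free} and the proof of Theorem~\ref{thm:criterion}, its Gibbs measure is the law of $x=\Psi(\eta)$ with $\eta\sim\PP_\beta$. We say that an event holds {\it with high probability} if its probability tends to one as $\beta\to+\infty$.

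Let $\widehat x$ be the configuration $x$ with all the coins $c_1,c_2$ replaced by $0$, and let $N:=\lceil\delta^{-1/2}\rceil$. The next lemma says that the origin lies deep inside a room in which the machine has finished its work.

\begin{lemma}\label{lem:room}
There is a function $W$ of the noise, distributed as the output of the machine, such that with high probability the following holds: $|W|\leq\delta^{-1/4}$, and on $\ii0{N-1}^2$ the configuration $\widehat x$ takes values in $\cB$, has constant columns, and its rows are a subword of $WWW\cdots$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the set of lattice points in $[-\delta^{-5/4},N]\times[-\delta^{-9/4},N]$. It has $O(\delta^{-7/2})$ sites. At a given site, the conditions $r_1=r_2=\keep$, $z=0$ and absence of errors fail with probability $O(\delta^4)$. So with high probability they hold throughout $\Pi$. Then $h_1$ is constant along the rows of $\Pi$, and $h_2$ is constant along its columns.

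Let $-X$ be the largest $i\leq N$ with $h_2(i,0)=1$, and let $-Y$ be the largest $j\leq N$ with $h_1(0,j)=1$. The bits $h_2(i,0)$, $i\in\ZZ$, are independent, and so are the bits $h_1(0,j)$, $j\in\ZZ$. By \eqref{eq:density}, with high probability
\[
\delta^{-3/4}\leq X\leq\delta^{-5/4},\qquad\delta^{-7/4}\leq Y\leq\delta^{-9/4}.
\]

Feed the queue automaton with the coins of the sites $(-X+i,-Y+i)$, $i\geq1$, and let $W$ be the output of the simulated run. The coins are independent of $(X,Y)$, so $W$ has the required law. Since $e^{\alpha\beta}=\delta^{-1/4}$, Lemma~\ref{lem:queue} shows that with high probability $|W|\leq\delta^{-1/4}$ and the automaton prints $W$ cyclically from step $C_2\delta^{-1/2}\leq\delta^{-3/4}$ on.

Assume that all these events occur. In $\Pi$, the column $-X$ and the row $-Y$ are opaque, and the rectangle $\ii{-X+1}N\times\ii{-Y+1}N$ contains no opaque site and no error. Its contents are therefore those of Lemma~\ref{lem:quadrant}, translated by $(-X,-Y)$. A site $v\in\ii0{N-1}^2$ corresponds to $(i,j)=(v_1+X,v_2+Y)$. For large $\beta$ we have $i\geq\delta^{-3/4}$ and $j\geq\delta^{-7/4}\geq\ell i+2$. By Lemma~\ref{lem:quadrant} and \eqref{eq:letter}, $\widehat x_v=o_{v_1+X}$.
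\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
The absence of phase transitions is Proposition~\ref{prop:free}. Let $f$ be a local function. As all the measures involved are invariant, we may assume that $f$ depends on the sites of $\ii0R^2$. Each coin shows heads with probability at most $e^{-\beta}$, and the law of $\widehat x$ is invariant. Hence
\[
\mu_\beta^\theta(f)=\EE_\beta f(\widehat x)+o(1)=\EE_\beta\Big[\frac1{(N-R)^2}\sum_{v\in\ii0{N-R-1}^2}f(\sigma^v\widehat x)\Big]+o(1).
\]
On the event of Lemma~\ref{lem:room}, the summand is periodic along each row, with period $|W|$ and mean $\lambda_W(f)$. So the average equals $\lambda_W(f)+O(|W|/N)=\lambda_W(f)+O(\delta^{1/4})$. We conclude that $\mu_\beta^\theta(f)-\EE_{\beta,\theta}[\lambda_W(f)]\to0$.
\end{proof}

It remains to choose the machine. The following lemma, proved in the appendix, allows it to read the temperature and the coupling constant.

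\begin{lemma}\label{lem:thermometer}
There are a constant $C_3$ and a procedure using the two coins that, for every $\theta\in[1,2]$, with high probability stops within $e^{C_3\beta}$ steps and returns rational numbers $\widehat e,\widehat\beta,\widehat\theta$ with
\[
|\widehat e-e^\beta|\leq e^{-\beta},\qquad|\widehat\beta-\beta|\leq e^{-2\beta},\qquad|\widehat\theta-\theta|\leq e^{-2\beta}.
\]
\end{lemma}

A machine that runs this procedure and then a polynomial-time algorithm on its result is fast.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Let $\cB=\{1,2\}$. The machine outputs $1$ if $\lfloor\widehat e\rfloor$ is odd and $2$ otherwise. We apply Theorem~\ref{thm:simulation} with $\theta=1$. At $\beta_k=\ln(k+\frac12)$ we have $\lfloor\widehat e\rfloor=k$ with high probability. Since $\lambda_1=\delta_{\overline1}$ and $\lambda_2=\delta_{\overline2}$, the two limits follow.

For $d\geq3$, put a copy of this interaction on each plane parallel to $\ZZ^2\times\{0\}$. The finite-volume measures are products of planar ones. By (M), they converge to the product of copies of $\mu_\beta$ for all boundary conditions. This product is therefore the only Gibbs measure, and it has the stated limits.
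\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $b:=|\cB|+3$ and identify $\cB$ with $\{1,\dots,b-3\}$. We read a string of digits in base $b$ as a text. The digits in $\cB$ are letters, and the digits $0,b-2,b-1$ are spaces. A {\it complete word} is a maximal run of letters that is followed by a space.

The machine computes $m:=\lfloor\widehat\beta/b\rfloor$ and the first $m$ digits of the fractional part of $\widehat\theta$. It outputs the last complete word among these digits, or the letter $1$ if there is none. Let $\varphi_0,\varphi_1$ be given by Theorem~\ref{thm:simulation}.

With high probability $|m-\beta/b|\leq2$ and $b^{-m-1}>e^{-2\beta}\geq|\widehat\theta-\theta|$. If the digit of $\theta$ in position $m+1$ is neither $0$ nor $b-1$, then $\theta$ is at distance at least $b^{-m-1}$ from the multiples of $b^{-m}$. In that case the machine reads the true first $m$ digits of $\theta$. We write $\diamond$ for the space $b-2$.

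{\it Item 1.} Periodic measures are dense among the invariant measures of a one-dimensional full shift \cite{Parthasarathy}. So finitely many $\lambda_w$ form an $\varepsilon$-net of $\cS(\cB)$, for any $\varepsilon>0$. Each of them is the limit, as $l\to\infty$, of the measures of the prefixes of length $l$ of $www\cdots$. Hence
\[
\varepsilon(l):=\sup_{\nu\in\cS(\cB)}\ \min_{|w|=l}\|\lambda_w-\nu\|_*\longrightarrow0\qquad(l\to\infty).
\]
Since $(\nu_\beta)$ is slowly varying, for each fixed $s$
\[
\omega(k,s):=\sup\{\|\nu_\beta-\nu_{\beta'}\|_*:\ \beta,\beta'\geq k,\ |\beta-\beta'|\leq s\}\longrightarrow0\qquad(k\to\infty).
\]
We can therefore choose positive integers $l_k\to\infty$, with $l_k\leq l_{k+1}\leq l_k+1$, such that $\omega(k,5bl_k)\to0$.

Let an open subinterval of $[1,2]$ be given. Choose a string of $m_0$ digits, ending with $\diamond$, such that every number of $[1,2)$ whose expansion begins with it lies in this interval. Put $m_k:=m_{k-1}+l_k+1$, and choose a word $w_k$ of length $l_k$ with $\|\lambda_{w_k}-\nu_{bm_k}\|_*\leq\varepsilon(l_k)$. Let $\theta$ be the number whose digits are the chosen string followed by
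\[
w_1\diamond w_2\diamond w_3\diamond\cdots
\]
The space after $w_k$ is in position $m_k$, and no digit after position $m_0$ is $0$ or $b-1$.

With high probability, the output is thus $w_k$, where $m_k\leq m<m_{k+1}$. This index $k$ tends to infinity with $\beta$. Moreover $\beta\geq k$, $bm_k\geq k$ and $|\beta-bm_k|\leq b(l_{k+1}+3)\leq5bl_k$. So
\[
\|\lambda_W-\nu_\beta\|_*\leq\varepsilon(l_k)+\omega(k,5bl_k),
\]
and $\|\lambda_W-\nu_\beta\|_*\to0$ in probability. By convexity and Theorem~\ref{thm:simulation}, $\|\mu_\beta^\theta-\nu_\beta\|_*\to0$.

{\it Item 2.} The curve $\beta\mapsto\mu_\beta^\theta$ is continuous by (A), so $\cK(\theta)$ is non-empty, compact and connected. It is contained in $\cS(\cB)$ by Theorem~\ref{thm:simulation}, because $\cS(\cB)$ is closed and convex.

Conversely, let $\cK\subseteq\cS(\cB)$ be non-empty, compact and connected. For each $j\geq1$ choose a finite sequence in $\cK$ that is $1/j$-dense, has steps of size at most $1/j$, and starts where the previous sequence ended. Concatenate them into a sequence $(\nu_i)_{i\geq0}$, and interpolate linearly between consecutive integers. The resulting family is slowly varying and its set of accumulation points is $\cK$. We conclude by item 1.

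{\it Item 3.} Assign the measure $\nu_k$ to the inverse temperature $\beta_k$, for all large $k$, and interpolate linearly. As $\beta_{k+1}-\beta_k\to+\infty$, this family is slowly varying, and item 1 applies.

{\it Item 4.} The set of $\theta$ whose expansion contains every finite string infinitely often has full measure and is residual. Take such a $\theta$ and any word $w$. The string made of $\diamond w$ followed by six copies of $\diamond$ occurs arbitrarily far in the expansion. If the first of these six spaces is in position $i$, take $\beta=b(i+2)$. With high probability $i\leq m\leq i+4$, so the digits are read correctly and the output is $w$. Hence $\lambda_w\in\cK(\theta)$. As $\cK(\theta)$ is closed and the $\lambda_w$ are dense, $\cK(\theta)=\cS(\cB)$.
\end{proof}

\begin{remark}
The real parameter serves only to store non-computable data. Let $(w_k)$ be a computable sequence of words with $\|\lambda_{w_{k+1}}-\lambda_{w_k}\|_*\to0$. The machine can run its enumeration for $\lfloor\widehat\beta\rfloor$ steps and output the last word completed. With high probability, the index of this word is within one of the index reached after $\lfloor\beta\rfloor$ steps. So Theorem~\ref{thm:simulation} with $\theta=1$ realizes the set of accumulation points of $(\lambda_{w_k})$ by an integer-valued potential free of phase transitions.
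\end{remark}

\begin{remark}\label{rem:area}
When $|\cB|\geq2$, Theorem~\ref{thm:universal} cannot hold with all the invariant measures on $\Sigma^2(\cB)$ in place of $\cS(\cB)$. Under a Gibbs measure for a potential of range $R$, the inside and the outside of a square of side $n$ are independent given the at most $4Rn$ spins of its inner boundary layer. So the mutual information between two adjacent squares is at most $4Rn\ln|\cA|$, and this bound passes to the zero-temperature limit.

Now choose $k\geq1$ with probability $2^{-k}$, and repeat periodically a uniformly random square pattern of side $4^k$. The resulting measure is invariant. For $n=4^k$ its mutual information is at least $n^{3/2}\ln|\cB|-\ln2$. It is therefore not a zero-temperature limit for any finite-range potential.
\end{remark}

\appendix

\chapter{Computability results}

We prove the two lemmas on machines that were used above.

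\begin{proof}[Proof of Lemma~\ref{lem:queue}]
We take the machine to have one tape. The queue holds the visited part of the tape, with the scanned cell marked by the state of the machine, followed by an end marker. The first step creates this encoding from $\gamma_0$.

In one {\it turn} the automaton moves all the symbols from the front to the back. It keeps the last two symbols in its finite control, so that it can rewrite the scanned cell and its two neighbors, adding a blank at an end of the tape when necessary. When it removes the end marker, it appends in the same step the symbols it holds and then the marker. Hence the queue is never empty.

One turn simulates one step of the machine. If that step is a toss, the automaton uses the coin that it reads when it removes the marked cell. Whether a coin is used depends only on the previous coins, so the simulated tosses are independent and have the correct law. Each of the first $s$ turns takes $O(s)$ steps.

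When the machine halts, a last turn deletes everything except the letters of $W$. The automaton then enters a final state in which it removes a letter, prints it and appends it again. Before that moment it prints an arbitrary fixed letter.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thermometer}]
Let $p_1=1/(1+e^\beta)$ and $p_2=1/(1+e^{\theta\beta})$. Toss the first coin until it shows heads, and let $T$ be the number of tosses. With high probability $e^{0.9\beta}\leq T\leq e^{1.1\beta}$, and then $n:=T^{10}$ lies in $[e^{9\beta},e^{11\beta}]$.

Toss each coin $n$ more times, and let $S_1,S_2$ be the numbers of heads. We have $np_i\geq e^{7\beta}/2$. By Chebyshev's inequality, conditionally on $n$,
\[
\PP\Big(\Big|\frac{S_i}{np_i}-1\Big|>e^{-3\beta}\Big)\leq\frac{e^{6\beta}}{np_i}\leq2e^{-\beta}.
\]
So with high probability
\[
\frac{n-S_1}{S_1}=e^{\beta}\big(1+O(e^{-3\beta})\big),\qquad\frac{n-S_2}{S_2}=e^{\theta\beta}\big(1+O(e^{-3\beta})\big).
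\]
Compute rational numbers $L_1,L_2$ within $1/n$ of the logarithms of these two ratios. This takes time polynomial in $n$. Return
\[
\widehat e:=\frac{n-S_1}{S_1},\qquad\widehat\beta:=L_1,\qquad\widehat\theta:=\frac{L_2}{L_1},
\]
or arbitrary values if one of these operations is undefined. With high probability the errors are $O(e^{-2\beta})$, $O(e^{-3\beta})$ and $O(e^{-3\beta})$ respectively, and the total time is polynomial in $e^{11\beta}$.
\end{proof}

\end{document}
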